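\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsthm,amsmath}
\usepackage{times}

\newcommand{\At}{{\bf At}}
\newcommand{\tp}{{\rm tp}}
\newcommand{\CB}{{\rm CB}}
\newcommand{\Dir}{{\rm Dir}}
\newcommand{\acl}{{\rm acl}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\ind}{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{The main gap in $\aleph_1$ for atomic classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in ZFC that an $\omega$-stable atomic class has at most $\aleph_0$, exactly $2^{\aleph_0}$, or exactly $2^{\aleph_1}$ models of size $\aleph_1$. Conditions on the countable models decide which case holds. In the first two cases, every model of size $\aleph_1$ is determined by a countable list of dimensions. Excellence is not assumed. It follows that the number of models of size $\aleph_1$ of a complete sentence of $L_{\omega_1,\omega}$ never lies strictly between $2^{\aleph_0}$ and $2^{\aleph_1}$. If $2^{\aleph_0}<2^{\aleph_1}$, the trichotomy and the structure theorem hold for every complete sentence.
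\end{abstract}

Let $T$ be a complete theory in a countable language, let $\At$ be the class of its atomic models, and let $I(\At,\aleph_1)$ be the number of isomorphism types of size $\aleph_1$ in $\At$. By a standard translation \cite[\S 6]{Ba}, computing this number is the same problem as counting the models of size $\aleph_1$ of a complete sentence of $L_{\omega_1,\omega}$.

Baldwin, Laskowski and Shelah \cite{BLS25} regard $\At$ as unstructured when $I(\At,\aleph_1)=2^{\aleph_1}$ and as structured otherwise. They show that every structured class carries an ordinal-valued analogue of $U$-rank. Like its predecessors, that theorem gives a necessary condition for having few models. It does not say whether the uncountable models of a structured class can be classified, or how many of them there can be.

We answer both questions for $\omega$-stable classes, and therefore for all atomic classes when $2^{\aleph_0}<2^{\aleph_1}$. We isolate three conditions on countable models. If one of them fails, there are $2^{\aleph_1}$ models of size $\aleph_1$. If they all hold, every model of size $\aleph_1$ is built along a tree of height at most three and is determined by countably many cardinals. A second list of three conditions separates $I(\At,\aleph_1)\le\aleph_0$ from $I(\At,\aleph_1)=2^{\aleph_0}$. So the possible values are the ones familiar from first order theories.

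Section~2 gives the definitions and states the results as Theorem~\ref{main} and Corollary~\ref{cor}. Section~3 develops dimension theory over countable models. Section~4 proves the structure theorem, and Section~5 constructs the large families of models.

\section{Context}

An atomic class is {\em $\omega$-stable} if only countably many types over a countable atomic model are realized in atomic extensions. We use the following theorem of Shelah \cite{Sh83}; see also \cite[Theorem 18.16]{Ba}.

\begin{Fact}\label{wch}
If $2^{\aleph_0}<2^{\aleph_1}$ and $I(\At,\aleph_1)<2^{\aleph_1}$, then $\At$ is $\omega$-stable.
\end{Fact}

Without the hypothesis on cardinal arithmetic, structured classes are known to have dense pseudo-minimal types \cite{BLS16}, to be pcl-small \cite{LS}, and to be ranked \cite{BLS25}; see also \cite{BLS24}. We do not settle whether Fact~\ref{wch} is a theorem of ZFC. When $2^{\aleph_0}=2^{\aleph_1}$, our results say nothing about classes that are not $\omega$-stable.

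For countable first order theories the number of models of size $\aleph_1$ is at most $\aleph_0$, or $2^{\aleph_0}$, or $2^{\aleph_1}$. This is part of the solution of the spectrum problem \cite{Sh90,HHL}. Grossberg and Hart \cite{GH} extended the main gap to {\em excellent} atomic classes, and Grossberg and Lessmann \cite{GL} axiomatized the decomposition argument. As Grossberg and Hart point out, excellence is not a dividing line: a non-excellent class can even be $\aleph_1$-categorical \cite{HS}. These decompositions use prime models over independent systems of models. We do not have such models available, even over a pair. Instead we build a model by adding one element at a time, and we prove that the order of the additions does not matter.

Regular types, depth and tree decompositions are due to Shelah \cite{Sh90}; see \cite{HM} for an exposition. Our directions, and Lemma~\ref{ndop}, are adaptations of non-orthogonality classes and of NDOP. Our kinds play the role that eventually non-isolated types play in \cite{SHM}, and Lemma~\ref{witness} is in the spirit of \cite{BL}. Lemma~\ref{basic} is known \cite{Sh83,Ba}; compare also \cite{SV}. The final division into cases according to whether $2^{\aleph_0}<2^{\aleph_1}$ is the one used in \cite{LS}.

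\section{The dividing lines and statements of the main results}

{\bf From here on $\At$ is $\omega$-stable, all models are atomic, and all inclusions between models are elementary.}

The letters $C,D,K,L,M,P,Q$ denote countable models, and $N$ denotes a model of size at most $\aleph_1$. Tuples are finite. We write $S(A)$ for the set of types over $A$ realized in models containing $A$. Every countable atomic set lies in a countable model. Any two countable models containing a tuple $a$ are isomorphic over $a$; applying such an isomorphism is called {\em transport over $a$}.

The notions below are justified in Section~3. A type $p\in S(M)$ is {\em based} on $a\subseteq M$ if it is fixed by $\Aut(M/a)$. Transport over $a$ then gives a type $p|M'$ for every $M'\supseteq a$. We identify these types with $p$, and write $p|A$ for their restriction to a set $A\supseteq a$. A realization of $p|A$ is {\em generic} over $A$. We write $X\ind_M Y$, and call $X$ and $Y$ {\em independent} over $M$, if every tuple $x$ from $X$ realizes $\tp(x/M)|MY$. Otherwise they are {\em dependent}. We write $\CB(b/M)$ for the Cantor--Bendixson rank of $\tp(b/M)$ in $S(M)$. Finally, $M[b]$ denotes a {\em primary} model over $Mb$, that is, a countable model atomic over $Mb$.

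\begin{Definition}\label{dirs}
\begin{enumerate}
\item An element $c\notin M$, or its type, is {\em minimal} over $M$ if $\CB(d/M)\ge\CB(c/M)$ for every element $d\in M[c]\setminus M$. We then call $M\preceq M[c]$ a {\em step}.
\item Minimal types $\tp(c/M)$ and $q$ are equivalent if $M[c]$ realizes $q$. An equivalence class is a {\em direction}, and $\Dir(M)$ is the set of directions. Thus $\Dir(M)\subseteq\Dir(M')$ when $M\preceq M'$.
\item The {\em direction of the step} $M\preceq M[c]$ is that of $\tp(c/M)$. The members of $\Dir(M[c])\setminus\Dir(M)$ are {\em born} at the step.
\item The {\em depth} of a direction $r$, or of a step of direction $r$, is at least $n+1$ if a direction of depth at least $n$ is born at such a step.
\item If $c\in C$ is minimal over $M\preceq C$, then $C$ is {\em dominated by $c$ over $M$} if every element of $C\setminus M$ is dependent with $c$ over $M$.
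\item Let $r\in\Dir(M)$ have depth $1$. A {\em core} for $r$ is a countable model dominated over $M$ by a minimal element of direction $r$. Its isomorphism type over $M$ is a {\em kind} of $r$.
\end{enumerate}
\end{Definition}

By transport, these notions do not depend on the choice of a countable model containing the relevant bases. A direction is named by a base together with one of countably many defining schemes. Whether two names give the same direction depends only on their joint type. We therefore treat directions as imaginary elements and allow them to occur in tuples.

\begin{Definition}
$\At$ is {\em classifiable} if the following hold.
\begin{enumerate}
\item[(C1)] For every step $M\preceq M[c]$ and every tuple $e\subseteq M[c]$ containing $c$, the directions born at the step realize only finitely many types over $Me$.
\item[(C2)] Every direction has depth at most $2$.
\item[(C3)] Every direction of depth $1$ that is born at some step has finitely many kinds.
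\end{enumerate}
$\At$ is {\em slender} if the following hold.
\begin{enumerate}
\item[(S1)] $\Dir(C)\setminus\Dir(M)$ is finite whenever $C$ is dominated over $M$ by a minimal element.
\item[(S2)] $\Dir(M)$ realizes only finitely many types over each tuple from $M$.
\item[(S3)] Every direction of depth $1$ has finitely many kinds.
\end{enumerate}
\end{Definition}

Condition (S1) implies (C1). It also implies that all depths are at most $1$. Indeed, if a direction of positive depth is born at a step, then infinitely many further steps of that direction give a dominated model violating (S1), by Lemma~\ref{dom}. So (S1) alone implies classifiability.

\begin{Example}
Consider $n$ nested equivalence relations, where each class splits into infinitely many classes of the next relation and all classes are infinite. An element in a new class of the coarsest relation is minimal, and its direction has depth $n$. The class of models is slender for $n=1$, classifiable but not slender for $n=2$, and not classifiable for $n=3$.
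\end{Example}

\begin{Theorem}\label{main}
Let $\At$ be an $\omega$-stable atomic class.
\begin{enumerate}
\item If $\At$ is slender, then $I(\At,\aleph_1)\le\aleph_0$.
\item If $\At$ is classifiable but not slender, then $I(\At,\aleph_1)=2^{\aleph_0}$.
\item If $\At$ is not classifiable, then $I(\At,\aleph_1)=2^{\aleph_1}$.
\item {\rm (Propositions \ref{iso} and \ref{normal})} If $\At$ is classifiable, there is a countable set $\Pi$ such that every model of size $\aleph_1$ is the union of a chain of steps that is described by a function from $\Pi$ to the cardinals $\le\aleph_1$. This function determines the model up to isomorphism.
\end{enumerate}
\end{Theorem}

In (4), different functions may describe isomorphic models. Combining the theorem with Fact~\ref{wch} removes the hypothesis of $\omega$-stability.

\begin{Corollary}\label{cor}
Let $\Phi$ be any complete sentence of $L_{\omega_1,\omega}$.
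\begin{enumerate}
\item In ZFC, either $I(\Phi,\aleph_1)\le 2^{\aleph_0}$ or $I(\Phi,\aleph_1)=2^{\aleph_1}$.
\item Suppose $2^{\aleph_0}<2^{\aleph_1}$. Then $I(\Phi,\aleph_1)$ is at most $\aleph_0$, or $2^{\aleph_0}$, or $2^{\aleph_1}$. It is less than $2^{\aleph_1}$ if and only if the associated atomic class is $\omega$-stable and classifiable.
\end{enumerate}
\end{Corollary}

\section{Independence, towers, and domination}

\begin{Lemma}\label{basic}
\begin{enumerate}
\item Every $p\in S(M)$ is based on a tuple $a$. We may choose $a$ and a formula $\varphi_p\in p$ over $a$ so that, for any $M'\supseteq a$, every type in $S(M')$ containing $\varphi_p$, other than $p|M'$, has smaller rank than $p$.
\item $M[b]$ exists, is unique up to isomorphism over $Mb$, and embeds over $Mb$ in every model containing $Mb$.
\item Suppose $X\ind_M Y$ and $\tp(b/MX)$ is isolated. Then the same formula isolates $\tp(b/MXY)$, and $Xb\ind_M Y$.
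\item Independence over $M$ is symmetric.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The stabilizer of $p$ is a closed subgroup of $\Aut(M)$ of countable index, so it is open. The space $S(M)$ is countable and Polish. Let $\varphi_p$ isolate $p$ among the types of at least its rank, and use transport.

(2) $S(Mb)$ is also countable and Polish, so the isolated types over $Mb$ are dense.

(3) If a formula with parameters $x\subseteq X$ and $m\subseteq M$ is satisfied by a tuple from $Y$, then it is satisfied by any tuple from $M$ with the same type over $m$ and a base of $\tp(x/M)$. Hence an isolating formula over $MX$ remains isolating over $MXY$. The unique extension of $\tp(b/MX)$ must then be the one making $Xb$ independent from $Y$.

(4) Suppose not, and let $t$ be the type of a pair of tuples for which symmetry fails. Let $M_0=M$, let $e_n$ realize $t|M_n$, and put $M_{n+1}=M_n[e_n]$. Some formula $\varphi$ over $M$ has $\varphi(e_0,e_1)\wedge\neg\varphi(e_1,e_0)$. Let $M_\omega=\bigcup M_n$ and
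\[P_k=M_\omega[e'_k][e'_{k-1}]\cdots[e'_0],\]
where each $e'_j$ realizes $t$ over the preceding model. By (2) we may assume $P_k\preceq P_{k+1}$. By (3), $P_k\ind_{M_\omega}e'_j$ for $j>k$. So for each tuple $u$ from $P=\bigcup P_k$, all $e_n$ and $e'_j$ with $n,j$ large have the same type over $u$. Hence the types $\tp(e_n/P)$ converge to some $q\in S(P)$. Choose $u$ containing a base of $q$ and the parameters of $\varphi$. For large $n,j$ the tuples $e_n,e'_j$ have the same type over $u$, but $q$ contains $\varphi(e_n,x)\wedge\neg\varphi(e'_j,x)$. This is a contradiction.
\end{proof}

These facts apply to tuples containing directions, since a direction is a function of a real tuple. We use them freely, along with the evident transitivity of independence. If $K\ind_M P$ then $\Dir(K)\cap\Dir(P)\subseteq\Dir(M)$. If $M\preceq N$ is proper, an element of $N\setminus M$ of least rank is minimal.

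\begin{Lemma}\label{min}
Let $c$ be minimal over $M$, and let the element $d$ be dependent with $c$ over $M$.
\begin{enumerate}
\item $\CB(d/M)\ge\CB(c/M)$.
\item If $d$ is minimal, then $M[c]$ realizes $\tp(d/M)$, and every set independent from $c$ over $M$ is independent from $d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $q=\tp(d/M)$. Choose $a\subseteq M$ containing bases for both types and the parameters of $\varphi_q$, such that $\tp(cd/a)$ is not the type of an independent pair. Choose $d'\in M[c]$ with $\tp(cd'/a)=\tp(cd/a)$. Then $d'\notin M$, so
\[\CB(c/M)\le\CB(d'/M)\le\CB(d/M).\]
This proves (1). If $d$ is minimal, symmetry gives equality, so $d'$ realizes $q$. Suppose also that $x\ind_M c$. By transitivity, $c$ and $d$ are dependent over $M[x]$. By (1), $\CB(d/M[x])\ge\CB(c/M)=\CB(d/M)$, so $d\ind_M x$.
\end{proof}

So two minimal types are equivalent exactly when they have dependent realizations, and this is an equivalence relation. Two steps over $M$ with the same direction embed in each other over $M$. Hence depth is well defined.

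A {\em tower} over $M$ is a continuous chain $(M_i)$ with $M_0=M$ in which each $M_i\preceq M_{i+1}$ is a step.

\begin{Lemma}\label{tower}
\begin{enumerate}
\item Let $c\in M[b]$ be minimal, and let $c'$ be a minimal element dependent with $c$. Then $\CB(b/M[c'])<\CB(b/M)$. Hence every tuple of $N\succeq M$ lies in a finite tower over $M$ inside $N$, and $N$ is the union of a tower over $M$.
\item Let $p\in S(M)$ be minimal, of direction $r$. In every tower over $M$ with union $N$, the number of steps of direction $r$ is the largest size of an independent set of realizations of $p$ in $N$. We denote it by $\dim(r,N/M)$.
\item Suppose the minimal elements of all the steps of direction $r$ in this tower realize $p$. Then a realization of $p$ that is independent from them over $M$ is generic over every model in the tower.
\item Given $M\preceq P$ and a countable tower over $M$ with union $C$, there is a tower over $P$ containing a copy of $C$ that is independent from $P$ over $M$. Its minimal elements are the copies of the given ones.
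\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Otherwise $M[b]\ind_M c'$ by Lemma~\ref{basic}.

(2) and (3). Let $I$ be an independent set of realizations of $p|K$, and let $K\preceq K[c]$ be a step. If $c\ind_K I$, then $I$ is still such a set over $K[c]$. If not, choose $d_1,\dots,d_n\in I$ dependent with $c$, with $n$ least. Over $K[d_1\dots d_{n-1}]$ the elements $c$ and $d_n$ are minimal and dependent. So the step has direction $r$, and $c\ind_K I\setminus\{d_n\}$ by Lemma~\ref{min}. Thus steps of other directions preserve $I$, and a step of direction $r$ removes at most one member. Conversely, every step of direction $r$ contains a realization of $p$ generic over its base. Both statements follow by induction along the tower.

(4) Realize the type of each minimal element generically over the current model, and embed the next primary model using Lemma~\ref{basic}(2),(3).
\end{proof}

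We refer to (4) as {\em adding a copy} of $C$ over $P$.

\begin{Lemma}\label{dom}
Let $c$ be minimal over $M$ and $M[c]\preceq C$. The following are equivalent.
\begin{enumerate}
\item[(a)] $C$ is dominated by $c$ over $M$.
\item[(b)] Every $r\in\Dir(M)$ has $\dim(r,C/M[c])=0$.
\item[(c)] Every set independent from $c$ over $M$ is independent from $C$.
\end{enumerate}
If they hold and $s\in\Dir(C)\setminus\Dir(M)$, then a minimal element $d$ is dependent with $s$ over $M$ if and only if it is dependent with $c$.
\end{Lemma}

\begin{proof}
Clearly (c)$\Rightarrow$(a)$\Rightarrow$(b). Assume (b), let $x\ind_M c$, and take a tower $(C_j)$ from $M[c]$ to $C$, with minimal elements $c_j$. We show $x\ind_M C_j$ by induction; limits are clear. Suppose it holds for $j$. Put $x$ in a finite tower over $M$, with union $K$, and add a copy of $K$ over $C_j$. The resulting model contains a copy of $C_j[x]$. Its steps have directions in the copy of $\Dir(K)$, which meets $\Dir(C_j)$ in $\Dir(M)$. So the direction of $c_j$ has dimension $0$ in $C_j[x]$ over $C_j$. By Lemma~\ref{tower}(3), $c_j\ind_{C_j}x$, and the induction continues.

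For the last statement, one implication is (c). For the other, choose a minimal $y\in M[s]\preceq C$. If $d\ind_M s$ then $d\ind_M y$. As $y$ is dependent with $c$, Lemma~\ref{min} gives $d\ind_M c$.
\end{proof}

Call a tuple $b$ {\em dominated by $c$} over $M$ if $M[bc]$ is. This depends only on $\tp(bc/M)$, is preserved on passing to the generic extension of this type, and holds for every tuple in a dominated model.

A step of depth $0$ is primary over any of its minimal elements. Indeed, let $c'\in M[c]$ be minimal. A step over $M[c']$ inside $M[c]$ would have its direction in $\Dir(M)$. It would therefore give an element independent from $c'$, and so from $c$, which is impossible.

\section{The structure of classifiable classes}

{\bf Throughout this section we assume (C1).} A {\em generator} of a step $M\preceq M[c]$ is a tuple $e\subseteq M[c]$ containing $c$. The step is primary over $Me$, so we also write it as $M[e]$.

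\subsection{Reordering towers}

\begin{Lemma}\label{ndop}
Suppose $M\preceq P$ and the type of the generator $e$ of a step $P\preceq P[e]$ is based on $M$. Then $P[e]$ contains a primary model $M[e]$ with
\[\Dir(P[e])=\Dir(P)\cup\Dir(M[e]).\]
In particular, every direction born at the step is dominated over $M$ by the minimal element of $e$.
\end{Lemma}

\begin{proof}
Let $L\preceq P[e]$ be maximal among the submodels that contain $Me$ and are independent from $P$ over $M$. Let $u\subseteq L$ contain $e$, and let $a\subseteq M$ be a base for $\tp(u/P)$. Transport from $P$ to $M$ over $a$ shows that $\tp(u/Me)$ is isolated. So $L$ is primary over $Me$.

Let $s$ be born at the step. By (C1), $\tp(su/P)$ has a finite orbit under $\Aut(P/a)$. Transporting the types in this orbit to $M$, and then taking their generic extensions to $P$, maps the orbit injectively into itself. This map is therefore onto, so $\tp(su/P)$ is based on $M$. Thus $Ls\ind_M P$, and hence $L[s]\ind_M P$. By maximality, $s\in\Dir(L)$.
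\end{proof}

\begin{Lemma}\label{front}
Consider a countable tower over $K$, with a generator chosen for each step. Suppose the type of one generator $e$ is based on $K$. Then there is a tower with the same union whose first step is generated by $e$, and whose other steps have the remaining generators in their old order. Each generator gives birth to the same directions as before.
\end{Lemma}

\begin{proof}
First let $e,f$ be independent generators of steps over a model $P$. By Lemma~\ref{basic}(3), both $P[e][f]$ and $P[f][e]$ are primary over $Pef$. So there is a single model $Q$ with submodels $L=P[e]$ and $P'=P[f]$ such that $L\preceq Q$ is a step generated by $f$ and $P'\preceq Q$ is a step generated by $e$. We have $L\ind_P P'$. By Lemma~\ref{ndop}, the directions of $Q$ outside $\Dir(P')$ are dominated over $P$ by the minimal element of $e$, and those outside $\Dir(L)$ by that of $f$. No direction outside $\Dir(P)$ is dominated by both. Hence $\Dir(Q)=\Dir(L)\cup\Dir(P')$.

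Now let $(P_i)$ be the given tower, with generators $e_i$ and $e=e_j$. We build a continuous chain $(L_i:i\le j)$ in which $P_i\preceq L_i$ is a step generated by a realization $e$ of the given type. Start with $L_0=K[e]$. At successors, apply the first paragraph with $P=P_i$ and $f=e_i$, identifying $L$ with $L_i$ and $P'$ with $P_{i+1}$, and put $L_{i+1}=Q$. At limits, the union is primary over $P_ie$ by Lemma~\ref{basic}(3). Finally, identify $L_j$ with $P_{j+1}$ over $P_je$. The computation of $\Dir(Q)$ shows that births are unchanged.
\end{proof}

\subsection{Frames and cells}

We treat two situations together.
\begin{enumerate}
\item[(i)] $L=M[c]$ is a step of depth at most $2$, $A=Mc$, and $R$ is the set of directions born at the step.
\item[(ii)] $\At$ is slender, $L$ is a countable model, $A=\emptyset$, and $R=\Dir(L)$.
\end{enumerate}
In both, $L$ is atomic over $A$, and all members of $R$ have depth at most $1$. For a tuple $b\subseteq L$, let $\acl(b)$ be the set of members of $R$ that are algebraic over $Ab$. It is finite, by (C1) or (S2).

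\begin{Lemma}\label{later}
Every $s\in R\setminus\acl(b)$ is born at a step inside $L$ whose base contains $Ab$ and whose direction lies in $R$. That direction has depth $1$, and $s$ has depth $0$.
\end{Lemma}

\begin{proof}
We use Neumann's lemma: a finite set all of whose points have infinite orbits can be moved off any given point. Suppose $s\notin\acl(b')$, where $b'\supseteq b$, and let $u$ satisfy a given formula over $Ab'$. Apply Neumann's lemma to $\Aut(L/Ab')$ and the set $\acl(b'u)\setminus\acl(b')$. It lets us choose $u$ so that $s\notin\acl(b'u)$. Iterating, we get $L^-\preceq L$ containing $Ab$ with $s\notin\Dir(L^-)$. So $s$ is born in a tower from $L^-$ to $L$. All steps of this tower have directions in $R$; in case (i) this is by Lemma~\ref{dom}.
\end{proof}

So only finitely many members of $R$ have depth $1$, and they lie in $\acl(\emptyset)$. Also, only finitely many directions are born at a step of depth $1$. We call them its {\em leaves}.

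Let $r\in\Dir(K)$ have depth $1$. A {\em frame} for $r$ is the type of a generator $f$ of a step of direction $r$, where $f$ lists the leaves $s_1,\dots,s_k$ and contains a base for a minimal type $q_j$ of each direction $s_j$. Let $\tau_r$ be the type of $(s_1,\dots,s_k)$. Steps of direction $r$ embed in each other. So every such step has $k$ leaves and contains a realization of the frame listing them. The model $K[s_j]$ contains a step of direction $r$, and hence all the leaves. Therefore the leaves are interalgebraic over a finite subset of $K$.

A core for $r$ is a tower of leaf steps over some $K[f]$, and we may take these steps to be generated by realizations of the $q_j$. By Lemma~\ref{basic}(3), the core is atomic over the union of $K[f]$ with this independent set. So its kind is determined by the frame and the {\em vector} of dimensions of the leaves over $K[f]$. In particular, every automorphism of $K$ fixing a base of the frame fixes every kind. Transport over such a base therefore identifies the kinds of $r$ over different models.

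\begin{Lemma}\label{cells}
In situation {\rm (i)} or {\rm (ii)}, there is a tuple $e\subseteq L$ with the following properties. (In situation {\rm (i)}, $e$ contains $c$.)
\begin{enumerate}
\item $e$ lists $\acl(e)$ and contains a base of a frame for each $r\in R$ of depth $1$.
\item $R\setminus\acl(e)$ is partitioned into tuples, called {\em cells}. Each cell realizes $\tau_r|Ae$ for one such $r$, called its {\em label}.
\item Let $L'$ be another countable model atomic over $Ae$. Every label-preserving injection from the cells of $L$ to those of $L'$ extends to an elementary embedding over $Ae$. Every label-preserving bijection extends to an isomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose the frames over $L$. Let $e$ contain their bases, and parameters making the entries of each $\tau_r$ interalgebraic. Let it also distinguish the finitely many distinct types obtained from the $\tau_r$ by selecting and permuting coordinates. Then adjoin $\acl(e)$.

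Let $b\supseteq e$ and $s\in R\setminus\acl(b)$. By Lemma~\ref{later}, $s$ is an entry of the list $x$ of leaves of a step over some $L_1\supseteq Ab$, and $x$ realizes some $\tau_r|L_1$. We claim that
\[\acl(bs)=\acl(b)\cup x.\]
The inclusion $\supseteq$ holds by the choice of $e$. Any member $s'$ of $\acl(bs)$ lies in $x$ or in $\Dir(L_1)$. In the second case, all conjugates of $s'$ over $Ab$ in $L_1$ have the same type over $Abs$, since $\tau_r$ is based on $e$. So there are finitely many of them, and $s'\in\acl(b)$.

Taking $b=e$, we see that the sets $\acl(es)\setminus\acl(e)$ partition $R\setminus\acl(e)$. Enumerate each so that it realizes some $\tau_r|Ae$; these are the cells. For arbitrary $b\supseteq e$, a cell with label $r$ either lies in $\acl(b)$ or realizes $\tau_r|Ab$. By induction, the type over $Ab$ of a sequence of distinct cells outside $\acl(b)$ depends only on their labels.

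This has two consequences. First, label-preserving injections are elementary over $Ae$. Second, a formula isolating the type of $b$ over $Ae\cup\acl(b)$ isolates its type over $AeR$, so $L$ is atomic over $AeR$. Now (3) follows from the usual facts about countable atomic models.
\end{proof}

The cells, their labels and their admissible enumerations are recognized within $R$ by formulas over $e$ and a fixed finite base. So they are not affected by the reordering in Lemma~\ref{front}.

\subsection{The structure theorem}

Assume that $\At$ is classifiable, and fix $M$. Assign a frame to each $r\in\Dir(M)$ of depth $1$. To each $r\in\Dir(M)$ of depth $2$, assign the type of a generator $e$ as in Lemma~\ref{cells}. A direction of depth $1$ born at a step with such a generator is assigned the frame that the lemma provides. By (C2), no other direction of positive depth is ever born.

A tower over $M$ is {\em standard} if each step of positive depth has a generator realizing the type assigned to its direction. We define the {\em pattern} of a step in a standard tower as follows.
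\begin{itemize}
\item A step of depth $0$ has the empty pattern.
\item The pattern of a step of depth $1$ is the vector whose $j$th entry is the number of steps of direction $s_j$. The vector of a cell is defined in the same way.
\item The pattern of a step of depth $2$ records, for each direction listed in $e$ and each pattern, the number of steps with that direction and pattern. It also records, for each label and each vector, the number of cells with that label and vector.
\end{itemize}
The {\em profile} of the tower records, for each $r\in\Dir(M)$ and each pattern, the number of steps with direction $r$ and that pattern.

\begin{Proposition}\label{iso}
Standard towers over $M$ of length $\omega_1$ with the same profile have unions that are isomorphic over $M$.
\end{Proposition}

\begin{proof}
Equality of profiles gives a bijection $h$ between the steps, and between the directions, of the two towers. It is the identity on $\Dir(M)$. It preserves the direction of a step and the step at which a direction is born. It matches the directions listed in corresponding generators, and it matches cells with cells of the same label. For a club of $\alpha$, it maps the first $\alpha$ steps onto the first $\alpha$ steps.

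Let $\alpha<\beta$ be consecutive points of this club. Let $g_0:K_0\to K_0'$ be an isomorphism between the $\alpha$th models that agrees with $h$ on directions and matches the generators of steps of positive depth. It suffices to extend $g_0$ to such an isomorphism between the $\beta$th models.

List the steps in $[\alpha,\beta)$ in order type at most $\omega$, so that each comes after the step at which its direction is born. Using Lemma~\ref{front}, we move them to the front one at a time, on both sides. This produces chains $(K_n)$, $(K_n')$, and we construct isomorphisms $g_n:K_n\to K_n'$. When a direction of depth $0$ first belongs to $\Dir(K_n)$, choose a minimal type based on $K_n$ that represents it. From then on, use realizations of this type as the generators of its steps, and realizations of its $g_n$-image on the other side. With this convention, the type of the next generator is always based on $K_n$, so Lemma~\ref{front} applies. Uniqueness of primary models extends $g_n$ to $g_{n+1}$. By Lemma~\ref{cells}(3), we can make $g_{n+1}$ agree with $h$ on the new cells.

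It remains to see that $\bigcup K_n$ is the whole $\beta$th model. If not, some element of that model is minimal over $\bigcup K_n$. Its direction $r$ lies in some $\Dir(K_n)$, and we may assume that it realizes the minimal type used for the steps of direction $r$. The generators of all these steps lie in $\bigcup K_m$. This contradicts Lemma~\ref{tower}(3), applied to the tower over $K_n$. The same argument applies on the other side.
\end{proof}

There are countably many patterns of depth at most $1$, but possibly continuum many of depth $2$. Call a pattern of depth $2$ {\em finite} if it involves only finitely many vectors, and call all other patterns of smaller depth finite as well. There are countably many finite patterns.

\begin{Lemma}\label{vectors}
Let $r$ have depth $1$ and finitely many kinds, and fix a frame for $r$. There is a finite set $V_r$ of vectors with the following property. Suppose $K\preceq N$ contains a base of the frame, and $c\in N$ is minimal over $K$ of direction $r$. Then $N$ contains a step $K[f]$ such that $f$ realizes the frame, its minimal element is dependent with $c$, and the vector $(\dim(s_j,N/K[f]))_j$ lies in $V_r$.
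\end{Lemma}

\begin{proof}
For each kind, fix one vector presenting it. Extend $K[c]$ inside $N$ by leaf steps to a core $C$ over which every leaf has dimension $0$ or $\aleph_1$ in $N$. Then $C$ is a tower over some $K[f]$ with one of the fixed vectors. The dimensions in $N$ are obtained from that vector by replacing some entries with $\aleph_1$.
\end{proof}

\begin{Proposition}\label{normal}
Every $N\succeq M$ of size $\aleph_1$ is the union of a standard tower in which all patterns are finite.
\end{Proposition}

\begin{proof}
By Lemma~\ref{tower}(1), it is enough to describe, given the current model $K$ and a minimal $c\in N$, a suitable standard step whose minimal element is dependent with $c$. If the direction $r$ of $c$ has depth $0$, or has depth $1$ and lies in $\Dir(M)$, any such step will do. If $r$ has depth $1$ and was born at an earlier step, use (C3) and Lemma~\ref{vectors}.

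Suppose $r$ has depth $2$. Choose $e\subseteq K[c]$ of the assigned type and a primary model $L=K[e]\preceq N$. We must replace $L$ by a primary model whose cells have only finitely many vectors. Call a direction {\em active} if it labels a cell of $L$; it then labels infinitely many.

By Lemma~\ref{cells}(3), there is a primary $L_0\preceq L$ that misses infinitely many cells with each active label. In a tower from $L_0$ to $L$, each missing cell is born at its own step, whose direction is its label. So every active direction has infinite dimension over $L_0$. Moreover, a standard step of active direction over $L_0$ can be taken inside $L$, so it is primary over $Ke$. By uniqueness, the same holds for such a step over any model primary over $Ke$.

Using Lemma~\ref{vectors}, build a tower $L_0\preceq L_1\preceq\cdots$ inside $N$ that has infinitely many standard steps of each active direction $r'$, all with vectors in $V_{r'}$. Its union $L_\omega$ is primary over $Ke$. By Lemma~\ref{cells}(3), there is a primary $L'\preceq L_\omega$ whose cells are exactly those born in this tower. Enlarge $L'$ by steps whose directions are entries of these cells, for as long as this is possible inside $L_\omega$. The result is still primary over $Ke$ and has the same cells. Each entry of a cell now has dimension $0$ in $L_\omega$ over $L'$. So it has the same dimension in $N$ over $L'$ as over the step at which it was born. Hence every cell of $L'$ has its vector in one of the finitely many sets $V_{r'}$, and we use the step $K\preceq L'$.

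The later steps of the depth $1$ directions listed in $e$ also have vectors in these finite sets. So the pattern of this step is finite.
\end{proof}

\begin{Corollary}\label{upper}
If $\At$ is classifiable then $I(\At,\aleph_1)\le2^{\aleph_0}$. If it is slender then $I(\At,\aleph_1)\le\aleph_0$.
\end{Corollary}

\begin{proof}
Every model contains a copy of $M$. Let $\Pi$ be the countable set of pairs consisting of a direction of $M$ and a finite pattern. The first bound follows from Propositions \ref{iso} and \ref{normal}.

Suppose $\At$ is slender. Given $N$, choose a countable $M\preceq N$ over which every member of $\Dir(M)$ has dimension $0$ or $\aleph_1$ in $N$. Choose $e\subseteq M$ as in situation (ii) of Lemma~\ref{cells}, with a type that does not depend on $N$. All directions of depth $1$ are listed in $e$. By (S3) and Lemma~\ref{vectors}, $N$ is the union of a standard tower in which their steps have patterns in a fixed finite set. The cells of $M$ have vectors with entries in $\{0,\aleph_1\}$.

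Record the number of steps of each pattern for each direction listed in $e$, and the number of cells of $M$ with each label and vector. This is a finite list of cardinals $\le\aleph_1$. If two models have the same list, Lemma~\ref{cells}(3) gives an isomorphism between their base models that matches the profiles. So they are isomorphic by Proposition~\ref{iso}.
\end{proof}

\section{Many models}

All models in this section are unions of continuous chains $(M_\alpha:\alpha<\omega_1)$, where $M_0=M$ and $M_{\alpha+1}$ is the union of a countable tower over $M_\alpha$. A direction is {\em large} in $N$ if it has dimension $\aleph_1$ over the countable submodels containing it. By Lemma~\ref{tower}, the large directions are those of uncountably many steps. To {\em make $r$ large} is to include a step of direction $r$ at every later stage. We add no steps other than those specified.

\subsection{Coding with large directions}

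\begin{Proposition}\label{continuum}
If {\rm (S1)} or {\rm (S2)} fails, then $I(\At,\aleph_1)\ge2^{\aleph_0}$.
\end{Proposition}

\begin{proof}
Suppose $C$ is dominated by $c$ over $M$ and $s_0,s_1,\ldots\in\Dir(C)\setminus\Dir(M)$ are distinct. Given a nonempty set $X$ of positive integers, choose $n_i\in X$ for $i<\omega_1$, taking each value cofinally often. At stage $i$, add a copy $C_i$ of $C$, with minimal element $c_i$, and make the copies of $s_0,\dots,s_{n_i-1}$ large.

Let $d$ be minimal over $M_\alpha$. The $c_i$ with $i\ge\alpha$ are pairwise independent over $M_\alpha$, so by Lemma~\ref{min} $d$ is dependent with at most one of them. By Lemma~\ref{dom}, the number of large directions dependent with $d$ over $M_\alpha$ is $n_i$ if $d$ is dependent with $c_i$, and $0$ if there is no such $i$. So for every $\alpha$, the set of positive numbers arising in this way is $X$. An isomorphism matches two filtrations on a club, so different sets $X$ give non-isomorphic models.

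Next, suppose that $r_0,r_1,\ldots\in\Dir(M)$ have distinct types over $e\subseteq M$. For nonempty $X\subseteq\omega$, form $N_X$ by making $r_n$ large for $n\in X$. For $e^*\subseteq N_X$, let $X(e^*)$ be the set of $n$ such that $\tp(re^*)=\tp(r_ne)$ for some large $r$. Then $X(e)=X$, and $X(e^*)$ depends only on $X$ and $\tp(e^*/M)$. As $S(M)$ is countable, each $N_X$ is isomorphic to only countably many $N_{X'}$.
\end{proof}

To get $2^{\aleph_1}$ models, we code one real at each of $\aleph_1$ places.

\begin{Lemma}\label{device}
Let $F_n:{\cal P}(\omega)\to{\cal P}(\omega)$ be Borel, for $n<\omega$. Suppose that for every sequence $(X_i:i<\omega_1)$ of nonempty subsets of $\omega$ there are a model $N\succeq M$ of size $\aleph_1$ and a set ${\cal X}(N)$, invariant under isomorphisms over $M$, such that
\[\{X_i:i<\omega_1\}\subseteq{\cal X}(N)\subseteq\{F_n(X_i):n<\omega,\ i<\omega_1\}\cup\{\emptyset\}.\]
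Then there are $2^{\aleph_1}$ models of size $\aleph_1$ that are pairwise non-isomorphic over $M$.
\end{Lemma}

\begin{proof}
The graph of each $F_n$ is meager. By Mycielski's theorem \cite[19.1]{Ke}, there is a perfect set $Z$ of nonempty sets such that $Y\ne F_n(X)$ for all $n$ and all distinct $X,Y\in Z$. If every $X_i$ lies in $Z$, then ${\cal X}(N)\cap Z=\{X_i:i<\omega_1\}$. There are $2^{\aleph_1}$ such subsets of $Z$.
\end{proof}

\begin{Proposition}\label{C12}
If {\rm (C1)} or {\rm (C2)} fails, there are $2^{\aleph_1}$ models of size $\aleph_1$ that are pairwise non-isomorphic over $M$.
\end{Proposition}

\begin{proof}
We first find a model $C$ dominated by some $c$ over $M$, a tuple $e\subseteq C$ containing $c$, and sets $Y_X\subseteq\Dir(C)\setminus\Dir(M)$ for $X\subseteq\omega$. We want a Borel rule that recovers $X$ from the set $Y_X$, equipped with the types of its tuples over $Me$.

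If (C1) fails, take $C=M[c]$, take directions $r_n$ born at this step with distinct types over $Me$, and let $Y_X=\{r_n:n\in X\}$.

If (C2) fails, there are steps $M\preceq L\preceq L_1\preceq L_2$ such that the direction of each of the last two is born at the preceding step, and some direction $s$ is born at the last. Let $c$ be the minimal element of the first step. Form $D$ by adding infinitely many copies of $L_2$ over $L_1$. Then form $C$ by adding infinitely many copies of $D$ over $L$. Let $s_{u,v}$ be the $v$th copy of $s$ in the $u$th copy of $D$.

By Lemma~\ref{dom}, $C$ is dominated by $c$ over $M$, and $D$ is dominated over $L$ by the minimal element of $L_1$. The pairs $(s_{u,v},s_{u,v'})$ with $v\ne v'$ all have the same type $\sigma$ over $L$, and they are dependent over $L$. The pairs with different first indices are independent over $L$, and they too all have the same type. Choose $e\subseteq L$ distinguishing these two types, and let $Y_X=\{s_{u,v}:u\in X,\ v\le u\}$. Then $u\in X$ if and only if the graph defined on $Y_X$ by the restriction of $\sigma$ to $Me$ has a maximal clique of size $u+1$.

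Now let $(X_i)$ be given. At stage $i$, add a copy $C_i$ of $C$, with tuples $c_i,e_i$, and make the copy of $Y_{X_i}$ large. The only other large direction is that of $c$. Let $e^*\subseteq N$ realize $\tp(e/M)$, with minimal element $c^*$. Apply the recovery rule, with $e^*$ in place of $e$, to the set of large directions dependent with $c^*$ over $M$. Call the result $X(e^*)$.

By Lemmas \ref{min} and \ref{dom}, this set of directions is either empty or the $i$th copy of $Y_{X_i}$ for a single $i$. In the first case $X(e^*)=\emptyset$. In the second, $X(e^*)=F(X_i)$ for a Borel function $F$ that depends only on $\tp(e^*/C_i)$, viewed as a member of the countable set $S(C)$. Also $X(e_i)=X_i$. So Lemma~\ref{device} applies to the set of all $X(e^*)$.
\end{proof}

\subsection{Coding with kinds}

{\bf In this subsection we assume (C1).} Different kinds need not differ in their large directions. We distinguish them by the types they omit.

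Let $r\in\Dir(K)$ have depth $1$. Let $b$ be a tuple containing a realization $f$ of a frame for $r$, with leaves $s_j$ and minimal types $q_j$. Say that $b$ {\em exhausts} $s_j$ in a model, over $K$, if that model omits $q_j|Kb$. A {\em witness} for a core $C$ over $K$ is a pair $(t,S)$, where $S$ is a set of leaves and $t=\tp(b/K)$ for some such $b\subseteq C$, with these properties:
\begin{itemize}
\item $b$ exhausts in $C$ every leaf outside $S$;
\item no tuple of $C$ extending $b$ exhausts a leaf in $S$.
\end{itemize}
Every core has a witness, because there are finitely many leaves and an extension of an exhausting tuple is exhausting.

\begin{Lemma}\label{witness}
Two cores with a common witness $(t,S)$ have the same kind. Moreover, $(t,S)$ is a witness for the {\em standard core} obtained from $K[b]$, where $b$ realizes $t$, by infinitely many steps of each direction in $S$.
\end{Lemma}

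\begin{proof}
Let $C'$ have the witness $(t,S)$, realized by $b'$. Suppose $b_1\supseteq b$ and $b_1'\supseteq b'$ have the same type over $K$, with $b_1'\subseteq C'$. We claim that every type over $Kb_1$ realized in a tower over $K[b_1]$ with directions in $S$ is realized in $C'$, over $Kb_1'$.

This is clear for $K[b_1]$ itself, and we use induction on the tower. A tuple $u$ in the next step $P[d]$, where $d$ realizes $q_j|P$, is isolated over $Pd$ by a formula with parameters $vd$, for some $v\subseteq P$ containing $b_1$. By induction, $v$ has a counterpart $v'$ in $C'$. Since $s_j\in S$, the model $C'$ realizes $q_j|Kv'$. The isolating formula then gives a counterpart of $u$.

If $C$ also has the witness $(t,S)$, realized by $b$, then $C$ is a tower over $K[b_1]$ with directions in $S$, for every $b_1\subseteq C$ extending $b$. So the claim gives a back-and-forth system over $K$ between $C$ and $C'$. For the standard core, the claim with $b_1=b$ shows that $b$ exhausts the leaves outside $S$. Clearly no tuple exhausts those in $S$.
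\end{proof}

We may therefore speak of witnesses for a kind. By transport, if $(t,S)$ is a witness for $\kappa$ over $K$ and $K\preceq P$, then $(t|P,S)$ is a witness for $\kappa$ over $P$.

\begin{Definition}
Let $K\preceq N$. A tuple $b\subseteq N$ {\em displays} the kind $\kappa$ over $K$ if, for some $S$ and some primary $K[b]\preceq N$:
\begin{enumerate}
\item $(\tp(b/K),S)$ is a witness for $\kappa$;
\item $b$ exhausts in $N$ every leaf outside $S$;
\item every leaf in $S$ has infinite dimension in $N$ over $K[b]$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{unique}
If $b,b'$ display $\kappa,\kappa'$ over $K$, and their minimal elements $c,c'$ are dependent over $K$, then $\kappa=\kappa'$.
\end{Lemma}

\begin{proof}
Let $S,S'$ be the associated sets of leaves. Let $Q\preceq N$ be the union of a finite tower over $K[b]$ containing $b'$. Let $K^*\preceq Q$ be maximal among the submodels containing $K$ that are independent from $c$ over $K$. By maximality, $Q$ is dominated by $c$ over $K^*$, so it is a core over $K^*$. By Lemmas \ref{min} and \ref{dom}, both $b$ and $b'$ are generic over $K^*$. So they have the same leaves.

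Extend $Q$ inside $N$ to a core $C$ over $K^*$ by infinitely many steps of each direction in $S$. No tuple exhausts a member of $S$ in $C$, whichever frame is used. So $(\tp(b/K^*),S)$ is a witness for $C$, and $S\subseteq S'$. By symmetry $S=S'$. Then $(\tp(b'/K^*),S')$ is also a witness for $C$, so $C$ has both kinds.
\end{proof}

\begin{Lemma}\label{persist}
Let $(t,S)$ be a witness for $\kappa$ over $K$, and let $K\preceq P$. Suppose $C\preceq N$ is a standard core for $(t|P,S)$, built on $b$, and all its leaves have dimension $0$ in $N$ over $C$. Then $b$ displays $\kappa$ over $K$.
\end{Lemma}

\begin{proof}
Only exhaustion needs proof. Let $c$ be the minimal element of $b$, fix a leaf $s_j\notin S$, and write $q=q_j$. If $x$ realizes $q|Kb$, then $xb$ is dominated by $c$ over $K$. So by Lemma~\ref{dom}:
\begin{quote}
$(*)$ If $K\preceq K'$ and $c\ind_K K'$, then $q|Kb$ implies $q|K'b$.
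\end{quote}
In particular, $C$ omits $q|Kb$, since it omits $q|Pb$. Suppose $x\subseteq N$ realizes $q|Kb$. Among the countable $Q$ with $C\preceq Q\preceq N$ that omit this type, choose one with $\CB(x/Q)$ least.

Let $K^*\preceq Q$ be maximal among the submodels containing $K$ that are independent from $c$ over $K$. Then $Q$ is a core over $K^*$, so $\Dir(Q)$ consists of $\Dir(K^*)$ and the leaves. The direction of a minimal element of $Q[x]\preceq N$ is not a leaf. So $Q[x]$ contains a minimal $y$ whose type over $Q$ is based on $K^*$. By Lemma~\ref{tower}(1) and the choice of $Q$, the model $Q[y]$ realizes $q|Kb$.

Let $\chi(z,v,y)$ isolate the type of a realization over $Qy$, where $b\subseteq v\subseteq Q$. The model $K^*[y]$ is independent from $Q$ over $K^*$. By $(*)$, the formula $\chi(z,v,y)$ implies $q|K^*[y]b$. Transport $K^*[y]$ onto $K^*$ over a base of $\tp(v/K^*)$. This map remains elementary when extended by the identity on $v$. It sends $y$ to some $y'\in K^*$ such that $\chi(z,v,y')$ is consistent and implies $q|K^*b$. So $Q$ realizes $q|Kb$, a contradiction.
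\end{proof}

\begin{Proposition}\label{kinds}
\begin{enumerate}
\item If {\rm (S3)} fails, then $I(\At,\aleph_1)\ge2^{\aleph_0}$.
\item If {\rm (C3)} fails, there are $2^{\aleph_1}$ models of size $\aleph_1$ that are pairwise non-isomorphic over $M$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Let $r\in\Dir(M)$ have distinct kinds $\kappa_n$, $n<\omega$, and let $a$ be a base of a frame for $r$. Choose a witness over $M$ for each $\kappa_n$. For nonempty $X\subseteq\omega$, form $N_X$ by adding at every stage one standard core of kind $\kappa_n$ for each $n\in X$.

We claim that the kinds of $r$ displayed over $M_\alpha$ are exactly the $\kappa_n$ with $n\in X$. These kinds are displayed, by Lemma~\ref{persist}. Conversely, suppose $b$ displays a kind over $M_\alpha$. A leaf of $b$ is born at the first step of a core added after $M_\alpha$. This leaf is dominated over $M_\alpha$ by the minimal element of $b$ and by that of the core. So these two elements are dependent, and Lemma~\ref{unique} applies.

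An isomorphism $g:N_X\to N_{X'}$ fixes $r$, the only large direction, and matches the filtrations on a club. Each kind is named by the frame over $a$ and a vector. So the action of $g$ on kinds is determined by $\tp(g(a)/a)$. Hence each $N_X$ is isomorphic to only countably many $N_{X'}$.

(2) Let $r$ be a direction of depth $1$, with distinct kinds $\kappa_n$, that is born at a step $M\preceq L$. Choose a generator $e$ of this step containing $r$ and a base of a frame for $r$. Choose witnesses over $L$ for the $\kappa_n$. Given $(X_i)$, add at stage $i$ a copy $L_i$ of $L$, containing $e_i$ and $r_i$. At every later stage, add a standard core for $r_i$ of the $n$th kind for each $n\in X_i$.

A realization $e^*$ of $\tp(e/M)$ names a direction $r^*\notin\Dir(M)$, together with a sequence of kinds of $r^*$. Let $X(e^*)$ be the set of $n$ such that the $n$th of these kinds is displayed over a club of countable submodels.

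Suppose $e^*\subseteq M_\alpha$ and $b$ displays a kind of $r^*$ over $M_\alpha$. Let $s$ be a leaf of $b$. There are three possibilities.
\begin{itemize}
\item $s$ is born at the step generated by some $e_i$ with $i\ge\alpha$. By Lemma~\ref{ndop}, it is dominated over $M_\alpha$ by the minimal element of $e_i$.
\item $s$ is a leaf of a core for some $r_i$ with $i\ge\alpha$. The frame of $r_i$ is based on $e_i$, so by Lemma~\ref{dom} $s$ is again dominated over $M_\alpha$ by the minimal element of $e_i$.
\item $s$ is a leaf of a core for some $r_i$ with $i<\alpha$, added after $M_\alpha$. Then it is dominated over $M_\alpha$ by the minimal element of that core.
\end{itemize}
In each case, the minimal element just named is dependent with that of $b$, and so has direction $r^*$. Since $r^*\notin\Dir(M)$, the third case holds and $r^*=r_i$.

So $X(e^*)=\emptyset$ unless $r^*$ is some $r_i$. If $r^*=r_i$, Lemmas \ref{unique} and \ref{persist} show that, for large $\alpha$, the kinds displayed over $M_\alpha$ are exactly those indexed by $X_i$. Hence $X(e_i)=X_i$. In general, $X(e^*)$ is the image of $X_i$ under a partial reindexing that depends only on $\tp(e^*/L_i)$. Now apply Lemma~\ref{device}.
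\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Part (4) is Propositions \ref{iso} and \ref{normal}. Part (1) and the upper bound in (2) are Corollary~\ref{upper}.

Suppose $\At$ is not slender. If (S1) or (S2) fails, apply Proposition~\ref{continuum}. Otherwise (C1) holds and (S3) fails, so Proposition~\ref{kinds}(1) applies. In either case $I(\At,\aleph_1)\ge2^{\aleph_0}$. This completes (2).

Suppose $\At$ is not classifiable. Then it is not slender, so (3) holds if $2^{\aleph_0}=2^{\aleph_1}$. Assume $2^{\aleph_0}<2^{\aleph_1}$. By Propositions \ref{C12} and \ref{kinds}(2), there are $2^{\aleph_1}$ models of size $\aleph_1$ that are pairwise non-isomorphic over a countable model $M$. There are at most $2^{\aleph_0}$ embeddings of $M$ into any one of them. So they represent $2^{\aleph_1}$ isomorphism types.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
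Part (2) follows from Fact~\ref{wch} and Theorem~\ref{main}. Part (1) follows from (2) if $2^{\aleph_0}<2^{\aleph_1}$, and is trivial otherwise.
\end{proof}

\end{document}
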